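# The Weyl remainder on rough domains: the sharp bound, the second term, and Pólya's inequalities at high energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the Dirichlet Weyl remainder of any open set of finite measure by the volume of a boundary layer one wavelength wide. This removes the logarithm from Courant's estimate. On bounded Lipschitz domains we prove Weyl's two-term formula for the unsmoothed counting function, with Dirichlet, Neumann or Robin conditions, assuming only that periodic billiard orbits have measure zero. With no dynamical assumption, we show that every bounded Lipschitz domain, in every dimension, satisfies both Pólya inequalities for all but finitely many eigenvalues.

## 1. Introduction

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be open. Put $\delta(x)=\operatorname{dist}(x,\Omega^c)$ and $c_d=(2\pi)^{-d}|B^d|$, where $B^d$ is the unit ball. Let $N^D(k)$ and $N^N(k)$ count the Dirichlet and Neumann eigenvalues below $k^2$. Weyl conjectured that
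$$N^{D/N}(k)=c_d|\Omega|k^d\mp\tfrac14c_{d-1}|\partial\Omega|k^{d-1}+o(k^{d-1}),\tag{1.1}$$
and Pólya conjectured that $N^D(k)\le c_d|\Omega|k^d\le N^N(k)$.

### Previous results

*Smooth domains.* Seeley [19] proved that the remainder after the volume term is $O(k^{d-1})$. Ivrii [11] proved (1.1) when periodic billiard orbits have measure zero. Bronstein and Ivrii [2] treat $C^1$ boundaries with an additional modulus of continuity for the normal. Safarov's quasi-Weyl formula describes the contribution of periodic orbits [18]. The resulting bounds of Safarov and Filonov [17] give Pólya's inequalities at high energy for smooth domains; see also the introduction of [20].

*Rough domains.* For Lipschitz domains the best general remainder has been $O(k^{d-1}\log k)$, which goes back to Courant [3]; see [12, 15]. Lapidus [13] obtained bounds without a logarithm when the Minkowski dimension of the boundary is strictly greater than $d-1$.

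A second term was known only after averaging in $k$. Frank and Geisinger [6] found it for eigenvalue sums on $C^1$ domains, with Robin coefficients as large as the frequency. Frank and Larson [7, 8] found it on Lipschitz domains for Riesz means of every order $\gamma>0$. The counting function is the case $\gamma=0$.

*Pólya's conjecture.* It is known for tiling domains, for balls ([5] and its sequels), and for several other special families. Tang and Wang [20] recently proved it for simply connected planar domains, and Baur [1] derived an exact formula for rectifiable Jordan domains. These last arguments are two-dimensional.

### New results

**Theorem A.** *There is a constant $C_d$ such that, for every open $\Omega\subset\mathbb R^d$ of finite measure and every $k>0$,*
$$\big|N^D(k)-c_d|\Omega|k^d\big|\le C_d\,k^d\,\big|\{x\in\Omega:\delta(x)<1/k\}\big|.$$

Thus the remainder is $O(k^{d-1})$ whenever the boundary has finite upper inner Minkowski content. For convex sets it is at most $C_d|\partial\Omega|k^{d-1}$. Cubes show that the order is optimal.

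Now let $\Omega$ be bounded and Lipschitz, that is, locally the region above a Lipschitz graph. As in [6], let $P_h$ be the operator of the form
$$h^2\int_\Omega|\nabla u|^2\,dx+h\int_{\partial\Omega}b_h|u|^2\,d\sigma,\qquad u\in H^1(\Omega),$$
where $b_h\to b$ in $L^\infty(\partial\Omega;\mathbb R)$ as $h\to0$. We also allow the Dirichlet operator, and then write $b\equiv\infty$. A fixed bounded Robin coefficient corresponds to $b=0$. Let $N_h$ count the eigenvalues of $P_h$ below $1$. Set $\kappa(0)=\frac14$, $\kappa(\infty)=-\frac14$, and otherwise
$$\kappa(b)=-\frac14+\frac1\pi\int_0^1(1-\eta^2)^{\frac{d-1}2}\frac{b\,d\eta}{b^2+\eta^2}+1_{b<0}\,(1+b^2)^{\frac{d-1}2}.$$

Write $\mathbb S$ for the unit sphere, $p=(x,\xi)\in\Omega\times\mathbb S$ and $dp=dx\,d\xi$. The unit-speed billiard flow is defined almost everywhere (Section 4). Let $T(p)\in(0,\infty]$ be the least period of $p$.

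**Theorem B.** *For every bounded Lipschitz domain,*
$$\limsup_{h\to0}\Big|h^{d-1}\big(N_h-c_d|\Omega|h^{-d}\big)-c_{d-1}\int_{\partial\Omega}\kappa(b)\,d\sigma\Big|\le\frac{\pi}{(2\pi)^d}\int_{\Omega\times\mathbb S}\frac{dp}{T(p)}\le\frac16c_{d-1}|\partial\Omega|.$$

Taking $h=1/k$ gives two corollaries. The second uses $\frac14-\frac16=\frac1{12}$.

**Corollary C.** *Weyl's formula (1.1) holds on every bounded Lipschitz domain whose periodic billiard orbits have measure zero.*

**Corollary D.** *On every bounded Lipschitz domain, as $k\to\infty$,*
$$N^D(k)\le c_d|\Omega|k^d-\big(\tfrac1{12}-o(1)\big)c_{d-1}|\partial\Omega|k^{d-1},$$
$$N^N(k)\ge c_d|\Omega|k^d+\big(\tfrac1{12}-o(1)\big)c_{d-1}|\partial\Omega|k^{d-1}.$$
*In particular, both Pólya inequalities hold strictly for all large $k$.*

We do not prove that periodic orbits always have measure zero, which is open even for smooth domains. The threshold in Corollary D is not effective.

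### Method

Theorem A rests on a matrix form of Boole's identity, averaged over Floquet boundary conditions. Lemma 3.2 was prompted by the area identity of [20] and by Krein's theorem on Volterra operators.

For Theorem B we start from Seeley's position-dependent propagation time and Ivrii's observation that one time direction suffices. Santaló's formula makes the resulting errors summable. We then prove the law of reflection for semiclassical measures of spectral clusters, in the spirit of [9] but for Lipschitz boundaries. The last step is related to Helton's clustering argument [10].

## 2. Two tools

**Cutoffs.** Let $\eta_s\ge0$ be a smooth radial mollifier supported in $B(0,s)$, obtained by scaling. Put
$$\zeta_s=\sin\big(\tfrac\pi2\,1_{\{\delta>2s\}}*\eta_s\big),\qquad \tilde\zeta_s=\cos\big(\tfrac\pi2\,1_{\{\delta>2s\}}*\eta_s\big).$$
Then $\zeta_s^2+\tilde\zeta_s^2=1$, with $\zeta_s=0$ on $\{\delta\le s\}$ and $\zeta_s=1$ on $\{\delta\ge3s\}$. Derivatives of order $j$ are $O(s^{-j})$. If $|\Omega|<\infty$, then $\zeta_s$ has compact support.

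**Counting.** For compact self-adjoint $K$, let $n(s,K)$ count the eigenvalues of modulus greater than $s$. Recall that
$$n(s+s',K+K')\le n(s,K)+n(s',K'),\qquad n(s,K)\le\|K\|_1/s.$$
The index of a form is the largest dimension of a subspace on which it is negative definite. It is subadditive. If $A$ is semibounded with compact inverse and $Q$ is bounded, the Birman–Schwinger principle gives
$$n(1,QA^{-1}Q^*)\le\operatorname{ind}(A-Q^*Q)-\operatorname{ind}(A+Q^*Q)\le n(\tfrac12,QA^{-1}Q^*).\tag{2.1}$$

For $\operatorname{Im}z>0$ let $\mathsf p_z$ be the Poisson probability measure on $\mathbb R$. For real $z$ let it be the point mass at $z$. The next lemma is essentially known; compare Pushnitski's formula for the spectral shift function [16].

**Lemma 2.1.** *Let $F(z)=\sum_j(x_j-z)^{-1}B_j$ be a finite sum, with $x_j\in\mathbb R$ and $B_j\ge0$ of finite rank. For $s>0$ and $\operatorname{Im}z>0$,*
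$$\text{(a)}\ \int_{\mathbb R}n(s,F(x))\,dx=\frac2s\sum_j\operatorname{Tr}B_j,\qquad\text{(b)}\ n(s,\operatorname{Im}F(z))\le4\int n(s,F(x))\,\mathsf p_z(dx).$$

*Proof.* We may work in finite dimension. For $\operatorname{Im}w<0$, the function $\operatorname{Tr}(F(z)-w)^{-1}$ is bounded and holomorphic in the upper half-plane, so it is the Poisson integral of its boundary values. Let $\kappa_j(z)$ be the eigenvalues of $F(z)$. Uniqueness of Stieltjes transforms in $w$ gives
$$\int n(s,F(x))\,\mathsf p_z(dx)=\sum_j\mathsf p_{\kappa_j(z)}(\mathbb R\setminus[-s,s]).\tag{2.2}$$
Take $z=iy$, multiply by $\pi y$ and let $y\to\infty$. Since $F(iy)=iy^{-1}\sum B_j+O(y^{-2})$, we get (a).

For (b), write $F(z)=A+iB$. The proof of (2.2) also applies to the function $t\mapsto A+tB$ at $t=i$. Hence the left side of (2.2) equals $\int n(s,A+tB)\,\mathsf p_i(dt)$. For $t\ge1$ we have $n(s,A+tB)+n(s,A-tB)\ge n(s,B)$, and $\mathsf p_i([1,\infty))=\frac14$. ∎

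## 3. Proof of Theorem A

By scaling, take $k=1$. Let $\mathbb T$ be a cube of side $L$ with opposite faces identified, and let $\Gamma=(2\pi/L)\mathbb Z^d$. For $\theta\in\mathbb R^d/\Gamma$, the functions $e_\xi=L^{-d/2}e^{i\xi\cdot x}$ with $\xi\in\theta+\Gamma$ form an orthonormal basis of $L^2(\mathbb T)$. Define
$$De_\xi=\xi e_\xi,\qquad q[u]=\|Du\|^2-\|u\|^2.$$
Brackets $\langle\cdot\rangle$ denote the average over $\theta$. Thus
$$\Big\langle L^{-d}\sum_{\xi\in\theta+\Gamma}g(\xi)\Big\rangle=(2\pi)^{-d}\int g,\qquad\langle\operatorname{ind}q\rangle=c_dL^d.\tag{3.1}$$
Write $\xi=(\xi',\xi_d)$. For $m\in L^2(\mathbb T)$, possibly vector-valued, put $[m]_\xi=|me_\xi\rangle\langle me_\xi|$.

**Lemma 3.1.** *Let $y(\xi')\in\mathbb R$ and $m_{\xi'}\in L^2(\mathbb T)$ be measurable, with $m_{\xi'}=0$ for large $|\xi'|$. For $0<a<R$ put*
$$K^{a,R}=\sum_{\xi\in\theta+\Gamma,\ -a<\xi_d-y(\xi')<R-a}\frac{[m_{\xi'}]_\xi}{\xi_d-y(\xi')}.$$
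*Then*
$$\frac1R\int_0^R\langle n(s,K^{a,R})\rangle\,da\le\frac2{s(2\pi)^d}\int\|m_{\xi'}\|^2\,d\xi'.$$

*Proof.* For fixed $\theta$, apply Lemma 2.1(a) to
$$F(a)=\sum_{0<\xi_d-y(\xi')<R}\frac{[m_{\xi'}]_\xi}{\xi_d-y(\xi')-a}.$$
Conjugation by $e^{-iax_d}$ turns $F(a)$ into $K^{a,R}$ at the parameter $\theta-(0,a)$. Average over $\theta$ and use (3.1). ∎

Put $\omega(\xi)=(1-|\xi'|^2)_+^{1/2}$. The next lemma produces the exact Weyl constant.

**Lemma 3.2.** *For real $\phi\in C^\infty(\mathbb T)$, the form $u\mapsto q[\phi u]+\|[\omega(D),\phi]u\|^2$ has average index at most $c_d|\{\phi\ne0\}|$.*

*Proof.* Let $U=\{\phi\ne0\}$ and $K=1_U\,\omega(D)D_d^{-1}1_U$, which is defined for almost every $\theta$. Use Lemma 3.1 with $y=0$ and $m_{\xi'}=\omega^{1/2}1_U$. For $0<t<1$ we have $K^{tR,R}\to K$ in norm as $R\to\infty$. Fatou's lemma gives
$$\langle n(1,K)\rangle\le2(2\pi)^{-d}|U|\int\omega\,d\xi'=c_d|U|.$$

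Let $v=\phi u$ and $f=D_dv$. Then $f=0$ almost everywhere off $U$, so $Kf=1_U\omega(D)v$. Off $U$ we have $\omega(D)v=[\omega(D),\phi]u$. Hence
$$q[v]\ge\|f\|^2-\|\omega(D)v\|^2\ge\|f\|^2-\|Kf\|^2-\|[\omega(D),\phi]u\|^2.$$
On a negative subspace of our form, therefore, $u\mapsto f$ is injective and $\|Kf\|>\|f\|$. Its dimension is at most $n(1,K)$. ∎

**Lemma 3.3.** *Let $V\ge0$ be bounded and let $\phi\in C^\infty(\mathbb T;[0,1])$. Put $Qu=(V^{1/2}u,[\omega(D),\phi]u)$ and $\Sigma=\|V\|_1+\|\nabla\phi\|_1$. Then*
$$\big|\langle\operatorname{ind}(q\pm Q^*Q)\rangle-c_dL^d\big|\le C\Sigma,$$
*where $C$ depends only on $d$ and a bound for $\|V\|_\infty$.*

*Proof.* We have $Qe_\xi=m_\xi e_\xi$, where
$$m_\xi=\Big(V^{1/2},\ \sum_{\eta\in\Gamma}(\omega(\xi+\eta)-\omega(\xi))\hat\phi(\eta)e_\eta\Big).$$
By (2.1) and (3.1) it suffices to show $\langle n(\frac12,K)\rangle\le C\Sigma$ for $K=\sum_\xi[m_\xi]_\xi/(|\xi|^2-1)$.

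*Symbol estimates.* Put $\varrho(\xi)=\min(1,||\xi'|-1|)$. Then
$$|\omega(\xi+\eta)-\omega(\xi)|^2\le C\min\big(1,|\eta|,|\eta|^2/\varrho(\xi)\big)\le C\min(1,|\eta|^{5/4})\,\varrho(\xi)^{-1/4}.$$
When $\xi$ is replaced by $\tilde\xi$, the difference $\omega(\xi+\eta)-\omega(\xi)$ changes by at most $C|\xi-\tilde\xi|^{1/2}$. Also, since $\|\phi(\cdot+y)-\phi\|_2^2\le|y|\|\nabla\phi\|_1$,
$$\sum_\eta\min(1,|\eta|^{9/8})|\hat\phi(\eta)|^2\le C\int_{\mathbb R^d}\frac{\|\phi(\cdot+y)-\phi\|_2^2}{(1+|y|)^{d+9/8}}\,dy\le C\Sigma.$$
Interpolate the two bounds for $\omega$ with weights $\frac9{10}$ and $\frac1{10}$. For $M_\xi=|m_\xi\rangle\langle m_\xi|$ this gives
$$\|M_\xi\|_1\le C\Sigma\varrho(\xi)^{-1/4},\qquad\|M_\xi-M_{\tilde\xi}\|_1\le C\Sigma|\xi-\tilde\xi|^{1/20}\big(\varrho(\xi)^{-1/4}+\varrho(\tilde\xi)^{-1/4}\big).\tag{3.2}$$
The integrals of $\varrho^{-1/4}$ over the spheres $|\xi|=r$ are bounded locally uniformly in $r$. Indeed, $\varrho\simeq|r^2-1-\xi_d^2|$ where $\varrho<\frac12$, and $\sup_c\int_{-C}^C|c-t^2|^{-1/4}dt<\infty$.

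*Decomposition of $K$.* Since $Q$ is bounded, the terms with $|\xi|>R_0$ have total norm at most $\frac14$ for a suitable constant $R_0$. Choose finitely many smooth $\chi_\iota\ge0$, supported in small balls centered on $\mathbb S$, whose sum is $1$ near $\mathbb S$. By (3.1) and (3.2), the terms with $|\xi|\le R_0$, weighted by $1-\sum\chi_\iota$, have average trace norm at most $C\Sigma$.

Near the support of $\chi_\iota$, the sphere is a graph $\xi_j=y$ over the other coordinates, with $y$ of fixed sign and bounded away from zero. Put $t=\xi_j-y$, so that $|\xi|^2-1=t(2y+t)$. Let $\xi^*$ be the point of this graph obtained from $\xi$ by changing $\xi_j$. For $1<a<2$, replace
$$\frac{\chi_\iota(\xi)M_\xi}{|\xi|^2-1}\qquad\text{by}\qquad1_{-a<t<3-a}\,\frac{\chi_\iota(\xi^*)M_{\xi^*}}{2yt}.$$
The difference has bounded support. By (3.2) its trace norm is at most
$$C\Sigma|t|^{-19/20}\big(\varrho(\xi)^{-1/4}+\varrho(\xi^*)^{-1/4}\big).$$
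This is integrable, since $|t|\simeq||\xi|-1|$ for small $t$. By (3.1), the replacement changes $K$ by an operator of average trace norm at most $C\Sigma$.

Up to sign, the new operator is of the type in Lemma 3.1, with $\xi_j$ in place of $\xi_d$ and $R=3$. For fixed $s$ and a suitable $a\in(1,2)$, it satisfies $\langle n(s,\cdot)\rangle\le C\Sigma/s$. Adding the finitely many pieces proves the lemma. ∎

**Proof of Theorem A.** Let $\Omega_1=\{0<\delta<1\}$. Choose the cube $\mathbb T$ to contain $\{\delta\ge\frac1{16}\}$ in its interior. For $s\in\{\frac1{16},\frac14\}$ put $V_s=|\nabla\zeta_s|^2+|\nabla\tilde\zeta_s|^2$. This function is bounded by a dimensional constant and supported in $\Omega_1$. The IMS formula reads
$$q[\zeta_su]+q[\tilde\zeta_su]=q[u]+\int V_s|u|^2.$$
Let $(\phi,\phi')$ be the pair $(\zeta_s,\tilde\zeta_s)$ in either order, and add $\|[\omega(D),\phi]u\|^2$ to both sides. Lemmas 3.2 and 3.3 give
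$$\langle\operatorname{ind}q[\phi'\,\cdot\,]\rangle\ge c_d\big(L^d-|\{\phi\ne0\}\cap\mathbb T|\big)-C|\Omega_1|.\tag{3.3}$$
With $\phi'=\zeta_{1/4}$, the left side is at most $N^D(1)$. This proves $N^D(1)\ge c_d|\Omega|-C|\Omega_1|$.

For the upper bound put $q'[u]=q[u]-\int V_{1/4}|u|^2$. On $H_0^1(\Omega)$, the same differential expressions satisfy $q[u]=q'[\zeta_{1/4}u]+q'[\tilde\zeta_{1/4}u]$. Since $\tilde\zeta_{1/4}u\in H_0^1(\Omega_1)$, the Berezin–Li–Yau bound $N^D_{\Omega_1}(k)\le C|\Omega_1|k^d$ yields
$$N^D(1)\le\operatorname{ind}q'[\zeta_{1/4}\,\cdot\,]+C|\Omega_1|.$$
This index is the same on $\Omega$ and on $\mathbb T$, for every $\theta$. The supports of $\zeta_{1/4}$ and $\tilde\zeta_{1/16}$ are disjoint, and $q'\le q$. By Lemma 3.3,
$$\operatorname{ind}q'[\zeta_{1/4}\,\cdot\,]+\langle\operatorname{ind}q[\tilde\zeta_{1/16}\,\cdot\,]\rangle\le\langle\operatorname{ind}q'\rangle\le c_dL^d+C|\Omega_1|.$$
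By (3.3) the second term is at least $c_d(L^d-|\Omega|)-C|\Omega_1|$. Hence $N^D(1)\le c_d|\Omega|+C|\Omega_1|$. ∎

## 4. Lipschitz domains: billiards and local regularity

From now on $\Omega$ is bounded and Lipschitz, with inner unit normal $\nu$.

**Billiards.** Apply the area formula to the projection of $\partial\Omega$ along $\xi$, whose Jacobian is $|\xi\cdot\nu|$. Almost every line parallel to $\xi$ meets $\partial\Omega$ in finitely many points, and at each of them there is a transversal tangent plane.

Call a maximal open segment in $\Omega$ a *chord*. Up to null sets, oriented chords are parametrized by their initial points in $\Sigma_+$, and also by their final points in $\Sigma_-$, where
$$\Sigma_\pm=\{(x,\xi)\in\partial\Omega\times\mathbb S:\pm\xi\cdot\nu>0\}.$$
Both parametrizations give the measure $d\mu=|\xi\cdot\nu|\,d\sigma\,d\xi$, and $dp=d\mu\,dt$ along chords.

Specular reflection $\Sigma_-\to\Sigma_+$ preserves $\mu$. So the billiard map is an invertible measure-preserving map of $\Sigma_+$. By Poincaré recurrence, almost every orbit has infinite length in both time directions. The billiard flow is therefore defined almost everywhere and preserves $dp$.

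Let $\ell(p)$ be the length of the chord through $p$. We obtain Santaló's formula
$$\int\frac{dp}{\ell(p)}=\mu(\Sigma_+)=|B^{d-1}|\,|\partial\Omega|.\tag{4.1}$$
Let $O_j\subset\Sigma_+$ be the set of points of least period $j$ for the billiard map. By invariance, $\int_{O_j}(\ell/T)\,d\mu=\mu(O_j)/j$. The set $O_1$ is empty, and $O_2\subset\{\xi=\nu\}$ is null. Hence $\int dp/T\le\mu(\Sigma_+)/3$, which is the second inequality in Theorem B.

**A larger class of operators.** Let $\tilde\delta\simeq\delta$ be Stein's regularized distance, so that $|\partial^\alpha\tilde\delta|\le C_\alpha\delta^{1-|\alpha|}$. In this section and the next we consider
$$P=P_h+v_hW,\qquad W=(1+\tilde\delta/h)^{-4},$$
for arbitrary real $v_h\to0$. Put
$$A=\frac{P-1}{2h},\qquad\tau=(2\pi)^dh^{d-1}\operatorname{Tr}.$$
Dilation turns $P$ into an operator $H=-\Delta+V$ on $\Omega_h=h^{-1}\Omega$. Let $\delta_h$ be the distance to $\partial\Omega_h$. By the trace inequality, the form of $H+C$ is equivalent to the squared $H^1$ norm, uniformly in small $h$.

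**Lemma 4.1.** *There are $C$, $\alpha>0$ and $p_0>2$, independent of small $h$, with the following property. Let $x\in\overline{\Omega_h}$, $B_r=B(x,r)\cap\Omega_h$, $u\in\operatorname{ran}1(H\le2)$ and $g=(H-1)u$. Then*
$$\|u\|_{C^\alpha(B_1)}\le C\big(\|u\|_{L^2(B_C)}+\|g\|_{L^2(\Omega_h)}\big),\qquad\|u\|_{W^{1,p_0}(B_1)}\le C\big(\|u\|_{L^2(B_C)}+\|g\|_{L^2(B_C)}\big).$$

*Proof.* Near the boundary, flatten the graph to $\{t=0\}$. The Robin term becomes
$$\int_{t=0}\beta(x')u\bar v=-\int_{t>0}\beta\,\partial_t(u\bar v),$$
with $\beta$ bounded. Reflect evenly, or oddly in the Dirichlet case. The result is an elliptic equation in divergence form with uniformly bounded real coefficients.

The second estimate is then Meyers' interior higher-integrability theorem [14]. For the first, note that $U(\cdot,s)=\cosh(s\sqrt H)u$ solves $(-\partial_s^2+H)U=0$, and that $\|U(\cdot,s)-u\cosh s\|\le C\|g\|$ for $|s|\le1$. Apply the De Giorgi–Nash estimate to $U$. ∎

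In particular, the kernels of $1(H<E)$ for $E\le2$ are uniformly bounded and equicontinuous.

## 5. The contribution of the boundary

Put $\mathcal K=c_{d-1}\int\kappa(b)\,d\sigma$ and
$$R_h(\varphi,E)=h^{d-1}\operatorname{Tr}\big(\varphi^2\,1(P<E)\big)-c_dE^{d/2}h^{-1}\int_\Omega\varphi^2.$$
Fix an even Schwartz function $\rho>0$ with $\int\rho=1$ and $\operatorname{supp}\hat\rho\subset[-\frac14,\frac14]$. Put $\rho_s(\lambda)=s\rho(s\lambda)$.

**Proposition 5.1.** *There is a function $\varepsilon(s)$, tending to $0$ as $s\to0$, such that the following hold for each small $s$ as $h\to0$.*

1. *$R_h(\zeta_s,E)$ and $R_h(\tilde\zeta_s,E)$ are bounded uniformly in $E\in[\frac12,2]$.*
2. *If $E_h\to1$, then $\limsup|R_h(\tilde\zeta_s,E_h)-\mathcal K|\le\varepsilon(s)$.*
3. *$\int_{|\lambda|<h^{-1/2}}R_h(\zeta_s,1+2h\lambda)\rho_s(\lambda)\,d\lambda\to0$.*
4. *For real $\varphi\in C_c^\infty(\{\delta>s\})$ and $\chi\in C_c^\infty(\{\frac12<|\xi|<2\})$, we have $\tau(\rho_s(A)\varphi\chi(hD)\varphi)\to\int\varphi^2\chi\,dp$.*

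*Proof.* **Step 1: wave packets.** Work in $\Omega_h$. Let $r\ge1$. Let $\varphi$ be real, supported in $\{\delta_h\ge r\}$ and in a ball of radius $Cr$, with $|\partial^\alpha\varphi|\le C_\alpha r^{-|\alpha|}$. For $\theta\in\mathbb S$, let $L(\theta)\ge r$ be the length of the maximal interval of $t$, containing $0$, on which
$$\operatorname{supp}\varphi+t\theta\subset\{\delta_h\ge r/2\}.$$
Let $\mu_\xi$ and $\mu^0_\xi$ be the spectral measures of $\varphi e^{i\xi\cdot x}$ for $H$ and for $-\Delta$ on $\mathbb R^d$. They have equal mass, and Plancherel's theorem gives
$$\operatorname{Tr}\big(\varphi^21(H<E)\big)-c_dE^{d/2}\int\varphi^2=(2\pi)^{-d}\int(\mu_\xi-\mu_\xi^0)\big((-\infty,E)\big)\,d\xi.\tag{5.1}$$

Let $E\in[\frac12,2]$. For both operators,
$$\|(H-|\xi|^2)^j\varphi e^{i\xi\cdot x}\|\le C_jr^{d/2}\big((1+|\xi|)/r\big)^j.$$
By Chebyshev's inequality, the region $|\xi|\notin[\frac12,2]$ contributes $O(r^{d-2})$ to (5.1).

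For $|\xi|\in[\frac12,2]$ and $\theta=\xi/|\xi|$, consider
$$u_t(x)=e^{i\xi\cdot x-it|\xi|^2}(\varphi+it\Delta\varphi)(x-2t\xi).$$
Then $\|(i\partial_t+\Delta)u_t\|\le C|t|r^{d/2-4}$. For at least one sign of $t$, the support of $u_t$ stays in $\{\delta_h\ge r/2\}$ while $|t|\le L(\theta)/8$. There $|V|\le Cr^{-4}$. Duhamel's formula for both operators gives, for that sign of $t$,
$$|\hat\mu_\xi(t)-\hat\mu_\xi^0(t)|\le C(|t|+t^2)r^{d-4},\qquad|t|\le\min(L(\theta)/8,\,r^2).\tag{5.2}$$
Since $\hat\mu(-t)=\overline{\hat\mu(t)}$, this holds for both signs.

Let $F$ and $F^0$ be the distribution functions of $\int_{1/2}^2\mu_{a\theta}\,a^{d-1}da$ and of its free analogue. We have
$$\int_{1/2}^2|\hat\varphi(\eta-a\theta)|^2\,da\le C_jr^{2d-1}\big(1+r\operatorname{dist}(\eta,[\tfrac12,2]\theta)\big)^{-j}.$$
Integration over spheres gives $\sup(F^0)'\le Cr^d$. Esseen's smoothing inequality states that
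$$\sup|F-F^0|\le C\int_{-t_0}^{t_0}\frac{|\widehat{dF}-\widehat{dF^0}|}{|t|}\,dt+\frac C{t_0}\sup(F^0)'.$$
Take $t_0=\min(L(\theta)/8,r^{4/3})$ and integrate over $\theta$. The modulus of (5.1) is then at most
$$Cr^d\Big(r^{-4/3}+\int_{\mathbb S}\frac{d\theta}{L(\theta)}\Big).\tag{5.3}$$

**Step 2: the interior.** Take $r=s/h$ and the function $\zeta_s(h\,\cdot)$. Then (5.3) proves (1) for $\zeta_s$.

Averaging against $\rho_s(\lambda)$, with $E=1+2h\lambda$, involves only times $|t|\le r/8$. By Fourier inversion and (5.2), the average of $(\mu_\xi-\mu_\xi^0)((-\infty,E))$ is $O(r^{d-2})$ for $|\xi|\in[\frac12,2]$. For these $\xi$, truncation to $|\lambda|<h^{-1/2}$ costs $O(h^\infty)$. The other $\xi$ were estimated in Step 1. This proves (3).

In (4), estimate (5.2) likewise lets us replace $P$ by the free operator, with error $O(h)$. The free trace is
$$h^{-1}\int\rho_s\Big(\frac{|\eta|^2-1}{2h}\Big)\chi_h(\eta)\,d\eta,\qquad\chi_h=\chi*(2\pi h)^{-d}|\hat\varphi(\cdot/h)|^2.$$
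Since $\chi_h\to\|\varphi\|_2^2\,\chi$ uniformly, (4) follows.

**Step 3: intermediate distances.** Return to $\Omega$. For large $M$ and $3Mh\le s$,
$$\tilde\zeta_s^2=\tilde\zeta_{Mh}^2+(\zeta_{Mh}\tilde\zeta_s)^2.$$
We estimate the contribution of the last term.

The Lipschitz condition gives $c_0\in(0,1)$ and $r_0>0$ with the following property. If $0<\delta(x)<r_0$, there is a unit vector $e$ such that
$$B(z+te,c_0t)\subset\Omega\qquad\text{for }z\in\Omega\cap B(x,2r_0),\ 0<t<r_0.$$
Take a Whitney partition $\sum\varphi_j^2=1$, with $\varphi_j$ supported in $B(x_j,r_j)$ and $r_j=c_0\delta(x_j)/8$. For the balls near the boundary, with corresponding vectors $e_j$, put
$$B_j^*=B\big(x_j-\tfrac12\delta(x_j)e_j,\,r_j\big).$$
These balls lie in $\Omega$ and have bounded overlap.

If $y\in B_j^*$, $|t|\le r_0$ and $y+t\theta\in\Omega$, then $B(x_j+t\theta,3r_j)\subset\Omega$. So a chord through $B_j^*$ guarantees a whole tube through $B(x_j,r_j)$. In the original units,
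$$L_j(\theta)\ge\min(\ell(y,\theta),r_0)\ge c\,\ell(y,\theta)\qquad(y\in B_j^*).$$
Apply (5.3) to $\varphi_j\zeta_{Mh}\tilde\zeta_s$, average over $y\in B_j^*$, and sum over $j$. We get
$$|R_h(\zeta_{Mh}\tilde\zeta_s,E)|\le Ch^{1/3}\int_{\delta>Mh/2}\delta^{-4/3}+C\int_{\delta(x)<6s}\frac{dp}{\ell(p)}\le CM^{-1/3}+\varepsilon(s).\tag{5.4}$$
Here $\varepsilon(s)$ is the second term, which tends to zero by (4.1).

**Step 4: the boundary layer.** Lemma 4.1 gives $|R_h(\tilde\zeta_{Mh},E)|\le CM$, which completes (1).

Write the boundary locally as a graph of $f$. Blow up at a point where $f$ is differentiable and which is a Lebesgue point of $\nabla f$ and of $b$. The rescaled domains converge locally to a half-space $\mathbb H$. After flattening, the coefficients converge boundedly and locally in measure to those of the half-space operator $H^b$ with constant boundary coefficient $b$.

For $g\in C_c^\infty(\mathbb H)$ and large real $z$, the functions $(H+z)^{-1}g$ are bounded in $H^1$. Every weak local limit solves the half-space problem. Hence $\langle g,(H+z)^{-1}g\rangle\to\langle g,(H^b+z)^{-1}g\rangle$, and the spectral measures of $g$ converge weakly. The operator $H^b$ has no eigenvalues. By polarization and equicontinuity, the kernels of $1(H<E_h)$ therefore converge locally uniformly in $\mathbb H$ to that of $1(H^b<1)$.

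By separation of variables, as in [6], the diagonal $e^b(t)$ of this kernel at height $t$ satisfies
$$\frac{e^b(t)-c_d}{c_{d-1}}=\frac1\pi\int_0^1(1-\eta^2)^{\frac{d-1}2}\frac{(\eta^2-b^2)\cos2t\eta+2b\eta\sin2t\eta}{\eta^2+b^2}\,d\eta+1_{b<0}(1+b^2)^{\frac{d-1}2}\,2|b|e^{2bt}.$$
For $b=\infty$ the fraction in the integrand is $-\cos2t\eta$. Let $\psi$ be the profile of $\tilde\zeta_1^2$ for a half-space. Dominated convergence in graph coordinates gives
$$R_h(\tilde\zeta_{Mh},E_h)\to\mathcal K_M:=\int_{\partial\Omega}\int_0^\infty\psi(t/M)\big(e^{b(x)}(t)-c_d\big)\,dt\,d\sigma.$$

As $M\to\infty$, the function $\int_0^\infty\psi(t/M)\cos(2t\eta)\,dt$ stays bounded in $L^1(0,\infty)$ and concentrates at $\eta=0$ with mass $\pi/4$. The corresponding sine integral is $O(1/\eta)$ and tends to $1/(2\eta)$. So the inner integral is uniformly bounded and tends to $c_{d-1}\kappa(b(x))$. Thus $\mathcal K_M\to\mathcal K$, and (5.4) yields (2). ∎

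## 6. Few states concentrate at the boundary

From now on $P=P_h$. Fix $\Lambda$ and let $\Pi=1(|A|\le\Lambda)$. Parts (1) and (2) of Proposition 5.1 give
$$\tau(\Pi)\le C_\Lambda,\qquad\lim_{s\to0}\limsup_{h\to0}\tau(\tilde\zeta_s^2\Pi)=0.\tag{6.1}$$
We need a stronger statement at distance $h$ from the boundary.

**Lemma 6.1.** *For every $\eta>0$ there are a constant $K$ and, for all small $h$, orthogonal projections $G\le\Pi$ with*
$$\tau(\Pi-G)\le\eta,\qquad GWG\le Kh.$$

*Proof.* Otherwise there are sequences $h\to0$ and $K_h\to\infty$ with $\tau(1(\Pi W\Pi>K_hh))>\eta$. Put $v=K_h^{-1/2}$ and
$$D_h(E)=\tau\big(1(P-vW<E)-1(P+vW<E)\big)\ge0.$$
Proposition 5.1 applies to both operators, with the same $\mathcal K$. Thus $D_h\le C$ on $[\frac12,2]$, and
$$\limsup_h\int_{|\lambda|<h^{-1/2}}D_h(1+2h\lambda)\rho_s(\lambda)\,d\lambda\le C\varepsilon(s).$$
Let $z=1+2ih/s$. In the variable $\lambda$, the measure $\mathsf p_z$ has density at most $C_R\rho_s$ on $\{|s\lambda|\le R\}$ and mass at most $1/R$ elsewhere. Hence
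$$\limsup_h\int_{1/2}^2D_h\,d\mathsf p_z\le CC_R\,\varepsilon(s)+C/R.$$
Choose $R$, and then $s$, to make this less than $\eta/4$.

Take $\chi\in C_c^\infty((\frac12,2);[0,1])$ equal to $1$ near $1$. Put $F(E)=W^{1/2}\chi(P)(P-E)^{-1}W^{1/2}$. For real $E$ outside the spectrum and small $h$,
$$\|F(E)-\chi(E)W^{1/2}(P-E)^{-1}W^{1/2}\|\le\|\chi'\|_\infty\le1/v.$$
By (2.1), $(2\pi)^dh^{d-1}n(2/v,F(E))\le1_{[1/2,2]}(E)D_h(E)$. Lemma 2.1(b) now gives
$$(2\pi)^dh^{d-1}n(2/v,\operatorname{Im}F(z))<\eta.$$
But $\operatorname{Im}F(z)\ge ch^{-1}W^{1/2}\Pi W^{1/2}$ with $c=c(s,\Lambda)>0$, and eventually $cK_h>2/v$. This is a contradiction. ∎

## 7. The law of reflection

For $a\in C_c^\infty(\Omega\times\mathbb R^d)$, let $\operatorname{Op}(a)$ be its $h$-quantization, with kernel cut off to a compact subset of $\Omega\times\Omega$. We use only the interior calculus [21, Chapters 4–5]: the product and adjoint rules, Gårding's inequality, and
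$$i[A,\operatorname{Op}(a)]=\operatorname{Op}(Xa)+O(h),\qquad X=\xi\cdot\nabla_x.$$
If $\varphi\in C_c^\infty(\Omega)$ and $\chi\in C_c^\infty(\mathbb R^d)$ equals $1$ near $\mathbb S$, ellipticity gives $(1-\chi(hD))\varphi\Pi=O(h)$ from $L^2$ to semiclassical $H^1$. Since $\tau(\Pi)$ is bounded, such errors disappear in all the traces below.

Fix a sequence $h\to0$. We pass to subsequences freely. There is a positive Radon measure $m$ on $\mathbb R\times\Omega\times\mathbb S$ with
$$\tau\big(g(A)\operatorname{Op}(a)\big)\to\int g(\lambda)a(p)\,dm,\qquad g\in C_c(\mathbb R).$$
In Proposition 5.1(4) we may pass to this limit with $g=\rho_s$. Indeed, by part (1) the spectral measures involved have bounded mass on unit intervals in $\{|\lambda|\le h^{-1/2}\}$, and their total mass is $O(1/h)$. Since $\rho_s>0$, we can therefore disintegrate $m=m_p(d\lambda)\,dp$, and
$$\int\rho_s\,dm_p=1\quad\text{for a.e. }p=(x,\xi)\text{ with }\delta(x)>s.\tag{7.1}$$
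By (6.1), $m_p(I)$ is integrable in $p$ for every bounded $I$.

Call a norm-bounded sequence $\gamma=\Pi\gamma\Pi$ *admissible*. It is a linear combination of four sequences between $0$ and $C\Pi$. So along a subsequence it has a *density* $w$:
$$\tau(\gamma\operatorname{Op}(a))\to\int aw\,dp,\qquad|w|\le Cm_p([-\Lambda,\Lambda]),\qquad\|w\|_1\le\limsup\tau(|\gamma|).$$

Let $\mathcal D$ be the domain of the generator of the billiard flow on $L^1(\Omega\times\mathbb S)$. It consists of the $w\in L^1$ that are locally absolutely continuous along almost every trajectory, including across reflections, with $Xw\in L^1$.

**Proposition 7.1.** *Let $\gamma$ be admissible, and let $\gamma$ and $\dot\gamma=i[A,\gamma]$ have densities $w$ and $\dot w$. Then $w\in\mathcal D$ and $Xw=\dot w$.*

*Proof.* **Step 1: reductions.** The interior calculus gives $Xw=\dot w$ on almost every chord. So $w$ has boundary values almost everywhere on $\partial\Omega\times\mathbb S$. We must show that they are invariant under reflection.

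Taking $\gamma=g(A)$ shows that $m_p$ is constant along chords. Let $Z_j\subset\Omega\times\mathbb S$ be the union of the chords that meet $\{\delta>1/j\}$. By (7.1), $w$ and $\dot w$ are bounded on each $Z_j$.

Replacing $\gamma$ by $G\gamma G$, with $G$ from Lemma 6.1, changes $w$ and $\dot w$ by $O(\eta)$ in $L^1$. The generator is closed, so we may assume $\gamma=G\gamma G$.

Work in $\Omega_h$. For a unit vector $u\in\operatorname{ran}G$, Lemmas 4.1 and 6.1 give
$$|u(x)|^2\le Ch(1+\delta_h(x))^4,\qquad|(H-1)u(x)|^2\le Ch^2.$$
By Bessel's inequality, the same bounds hold for the sums over any orthonormal family $(u_j)$ in $\operatorname{ran}G$. The second estimate of Lemma 4.1 and Minkowski's inequality then give
$$\Big\|\sum_j\big(|u_j|^2+|\nabla u_j|^2\big)\Big\|_{L^{p_0/2}(B(x,1)\cap\Omega_h)}\le Ch(1+\delta_h(x))^4.\tag{7.2}$$

**Step 2: almost tangential translations.** For smooth $a$ on $\mathbb R^d\times\mathbb S$ put
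$$\mathcal F(a)=\int_{\Omega\times\mathbb S}(wXa+\dot wa)\,dp.$$
We claim that, for $\varphi\in C_c^\infty(\mathbb R^d)$ and $y\in\mathbb R^d$,
$$|\mathcal F(\varphi(x)e^{iy\cdot\xi})|\le C(1+|y|)^4\int_{\partial\Omega}|\varphi|\,|y\cdot\nu|\,d\sigma.\tag{7.3}$$
We may assume that $\varphi$ is supported in a chart where $\Omega=\{x_d>f(x')\}$. In $\Omega_h$ put
$$\varphi_h=\varphi(h\,\cdot),\quad f_h=h^{-1}f(h\,\cdot),\quad t=x_d-f_h(x'),\quad g(x')=f_h(x'+y')-f_h(x')-y_d.$$
Choose $R=C(1+|y|)$ so that $|g|\le R/4$. Let $\vartheta$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, with $|\vartheta'|\le2$. Define
$$\Psi(x)=x+y+\big(0,\,g(x')\vartheta(t/R)\big).$$

In the coordinates $(x',t)$ this is the map $(x',t)\mapsto(x'+y',\,t-g+g\vartheta(t/R))$. It is uniformly bi-Lipschitz, preserves the region above the graph, and is the translation by $y$ for $t\ge R$. Its Jacobian $J=1+g\vartheta'(t/R)/R$ is Lipschitz and equals $1$ near the boundary. Moreover,
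$$|D\Psi-I|+|\nabla J|\le C\epsilon_h(x')1_{t<R},\qquad\epsilon_h=|g|/R+|\nabla g|.$$

Put $\tilde u=u\circ\Psi$ and $Bu=\varphi_h\tilde u$. Both $B$ and $B^*$ preserve the domain of the form $\mathfrak h$ of $H$. For $u,v\in\operatorname{ran}G$, a change of variables gives
$$\langle v,[H,B]u\rangle=\mathfrak h(v,Bu)-\mathfrak h(B^*v,u)=\int\nabla\varphi_h\cdot(\tilde u\nabla\bar v-\bar v\nabla\tilde u)+\mathcal E,\tag{7.4}$$
where
$$|\mathcal E|\le C\int_{t<R}\big(|\varphi_h|\epsilon_h+|\nabla\varphi_h|\big)(|v|+|\nabla v|)|\nabla\tilde u|+\int_{t=0}|\varphi_h|\,|\beta_h(x'+y')-\beta_h(x')|\,|v\tilde u|\,dx'.$$
Here $\beta_h$ is the rescaled function $b_h\sqrt{1+|\nabla f|^2}$. The last term is absent in the Dirichlet case.

Write $\gamma=\sum s_j|u_j\rangle\langle v_j|$, with bounded $s_j$ and orthonormal families in $\operatorname{ran}G$. Sum (7.4) with weights $s_j$ and multiply by $\frac i2(2\pi)^dh^{d-2}$.

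The left side becomes $-\tau(\dot\gamma B)$, which tends to $-\int\dot w\varphi e^{iy\cdot\xi}dp$. The main term on the right tends to $\int w(X\varphi)e^{iy\cdot\xi}dp$. With $\zeta_s^2$ inserted, both limits follow from the interior calculus, since $\Psi$ is a translation there. The remaining parts vanish as $s\to0$ by Cauchy–Schwarz and (6.1), because each term has an undifferentiated factor.

To estimate the errors, pass to the original variable $hx'$. By continuity of translations in $L^1$, we have, boundedly and in measure,
$$\epsilon_h\to|y'\cdot\nabla f-y_d|/R,\qquad\beta_h(\cdot+y')-\beta_h\to0.$$
The Robin errors therefore tend to zero, by the pointwise bounds of Step 1. For the other errors use Hölder's inequality and (7.2) on unit cubes. Let $q_0$ be conjugate to $p_0/2$, and let $Q$ run over the unit cubes of $\mathbb R^{d-1}$. The total is at most
$$CR^5h^{d-1}\sum_Q\Big(\sup_{Q\times[0,R]}|\varphi_h|\Big)\|\epsilon_h\|_{L^{q_0}(Q)}+o(1)\ \longrightarrow\ CR^4\int|\varphi(x',f(x'))|\,|y'\cdot\nabla f-y_d|\,dx'.$$
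This proves (7.3). Extending $a$ smoothly off the sphere and using Fourier inversion in $\xi$, we also get
$$|\mathcal F(a)|\le C\int_{\partial\Omega}\|a(x,\cdot)\|_{C^{d+6}(\mathbb S)}\,d\sigma.\tag{7.5}$$

**Step 3: localization at a boundary point.** Almost every $x_0\in\partial\Omega$ has the following properties.

- The boundary has a tangent plane at $x_0$, and $x_0$ is a Lebesgue point of $\nu$.
- For every $j$, $x_0$ is a Lebesgue point of the boundary values of $w1_{Z_j}$, regarded as an $L^1(\mathbb S)$-valued function.
- $r^{1-d}\int_{|x-x_0|<r}|\dot w|\,dp\to0$ as $r\to0$. For any integrable function this holds outside an $\mathcal H^{d-1}$-null set [4, §2.4].

Choose coordinates with $x_0=0$ and $\nu(x_0)=(0,1)$. Take $\psi\in C_c^\infty(\mathbb R^{d-1})$ with $\int\psi=1$, and $\chi\in C_c^\infty(\{|\xi'|<1\})$. Take $\vartheta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put
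$$a_r=r^{1-d}\psi\Big(\frac{x'-x_d\xi'/\xi_d}r\Big)\vartheta\Big(\frac{x_d}r\Big)\chi(\xi'),\qquad a_r^0=r^{1-d}\psi\Big(\frac{x'}r\Big)\vartheta\Big(\frac{x_d}r\Big)\chi(\xi').$$
Both functions are supported in $\{|x|\le Cr,\ |\xi_d|\ge c\}$.

The function $\chi(\xi')$ is a superposition of exponentials $e^{iy\cdot\xi}$ with $y\perp\nu(x_0)$. So (7.3) gives $\mathcal F(a_r^0)\to0$. On $\partial\Omega\cap B(0,Cr)$ we have $x_d=o(r)$, so (7.5) gives $\mathcal F(a_r-a_r^0)\to0$. Hence $\mathcal F(a_r)\to0$.

In $Xa_r$ only the factor $\vartheta$ contributes a derivative. So inside $\Omega$, for small $r$, the function $Xa_r$ is supported where $x_d\ge r$. From such a point, the ray in direction $\operatorname{sgn}(\xi_d)\xi$ stays in a fixed cone $\{x_d\ge c'|x|\}$. By differentiability, a wider cone lies in $\Omega$ near $0$. Hence all these chords belong to one $Z_j$, independent of $r$. The same holds for the chords with an endpoint $(x_0,\xi)$, $\xi'\in\operatorname{supp}\chi$.

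By the third property of $x_0$, the part of $\mathcal F(a_r)$ outside $Z_j$ is $o(1)$. Integrating along the chords of $Z_j$ gives
$$\mathcal F(a_r)=-\int_{\partial\Omega\times\mathbb S}(\xi\cdot\nu)\,w1_{Z_j}\,a_r\,d\sigma\,d\xi+o(1)\ \longrightarrow\ -\int_{\mathbb S}\xi_d\,w(x_0,\xi)\chi(\xi')\,d\xi.$$
So the last integral vanishes for every $\chi$. On each hemisphere $|\xi_d|\,d\xi=d\xi'$. Therefore $w(x_0,\xi',\xi_d)=w(x_0,\xi',-\xi_d)$ almost everywhere. ∎

Taking $\gamma=g(A)$, we see that $p\mapsto m_p$ is invariant under the billiard flow.

## 8. Proof of Theorem B

**Lemma 8.1.** *For almost every $p$, the measure $m_p$ is invariant under translation by $2\pi/T(p)$ if $T(p)<\infty$, and under all translations if $T(p)=\infty$.*

*Proof.* Let $I$ be a compact interval and $I_\epsilon$ its closed $\epsilon$-neighborhood. Let $\alpha\in\mathbb R$ and $I'=I_{2\epsilon}+\alpha$. Put $\|f\|_I^2=\int|f|^2m_p(I)\,dp$. We first show that, if $f\in\mathcal D$ and both $f$ and $Xf$ are bounded,
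$$\|f\|_I\le\|f\|_{I'}+\epsilon^{-1}\|(X-i\alpha)f\|_{I_\epsilon}.\tag{8.1}$$

Let $E(\cdot)$ be the spectral measure of $A$ and $O$ the interior of $I_\epsilon$. Write $\|Y\|_\tau^2=\tau(Y^*Y)$. For $B=\operatorname{Op}(a)$ and large $\Lambda$ put
$$Y=E([-\Lambda,\Lambda]\setminus I')\,B\,E(O).$$
Since $ABE(O)$ is uniformly bounded,
$$\|BE(O)\|_\tau\le\|E(I')B\|_\tau+\|Y\|_\tau+C/\Lambda,\tag{8.2}$$
with $C$ independent of $\Lambda$.

Choose $k\in L^1(\mathbb R)$ with $\int k(t)e^{it\lambda}dt=1/\lambda$ for $|\lambda|\ge\epsilon$. Put
$$\gamma=\int k(t)\,e^{it(A-\alpha)}Ye^{-itA}\,dt.$$
Then $\gamma$ is admissible, $[A,\gamma]-\alpha\gamma=Y$, and $\|\gamma\|_\tau\le\|Y\|_\tau/\epsilon$. Pass to a subsequence on which $\|Y\|_\tau\to y$ and the densities $w$ of $\gamma$ and $w_Y$ of $Y$ exist. By Proposition 7.1, $w_Y=-i(X-i\alpha)w$.

Since $Y=YE(O)$ and $\gamma=\gamma E(O)$, Cauchy–Schwarz gives
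$$\Big|\int\bar g\,w_Y\Big|\le y\|g\|_{I_\epsilon},\qquad\Big|\int\bar g\,w\Big|\le\frac y\epsilon\|g\|_{I_\epsilon}.$$
This holds first for test symbols $g$, and then for bounded measurable $g$ by approximation. Since the flow preserves $dp$, we have $\int X(\bar fw)\,dp=0$. Therefore
$$y^2=\lim\tau(B^*Y)=\int\overline{(a-f)}\,w_Y+i\int\overline{(X-i\alpha)f}\;w,$$
and so $y\le\|a-f\|_{I_\epsilon}+\epsilon^{-1}\|(X-i\alpha)f\|_{I_\epsilon}$. By (8.2), $\|a\|_I\le\|a\|_{I'}+y+C/\Lambda$. Let $\Lambda\to\infty$, and then let $a\to f$ boundedly and almost everywhere. This proves (8.1).

We apply (8.1) on flow-invariant sets $Z$ of two kinds.

*Periodic sets.* Suppose that $T<\infty$ and $\big|2\pi/T-|\alpha|\big|\le\epsilon^2$ on $Z$. Choose measurably one reflection point on each orbit, and let $t$ be the time elapsed since that point. With the appropriate sign, $f=1_Ze^{\pm2\pi it/T}$ satisfies $|f|=1_Z$ and $|(X-i\alpha)f|\le\epsilon^21_Z$.

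*Aperiodic sets.* Suppose that $T=\infty$ on $Z$. Rokhlin's lemma gives a tower of height $n$ for the billiard map that covers the chords of $Z$ up to $\mu$-measure $1/n$. Each trajectory crosses the tower during a time interval $[0,l]$. Put
$$f=e^{i\alpha t}\min\big(1,\ \epsilon^2t,\ \epsilon^2(l-t)\big)$$
on that interval, and $f=0$ elsewhere. Again $|(X-i\alpha)f|\le\epsilon^21_Z$. The base of the tower has measure $O(1/n)$, so $|f|\to1_Z$ in measure as $n\to\infty$.

In both cases, squaring (8.1) gives
$$\int_Zm_p(I)\,dp\le(1+\epsilon)\int_Z\big(m_p(I_{2\epsilon}+\alpha)+\epsilon\,m_p(I_\epsilon)\big)\,dp.$$
The integrands are flow-invariant and $Z$ is arbitrary, so the inequality holds pointwise almost everywhere on the sets considered. Use rational $\alpha$, rational $\epsilon$ and intervals with rational endpoints, and let $\epsilon\to0$. For periodic $p$ we get $m_p(I)\le m_p(I\pm2\pi/T(p))$. For aperiodic $p$ we get $m_p(I)\le m_p(I+\alpha)$ for every $\alpha$. These inequalities extend to all compact intervals by continuity from above. Both signs occur, so they are equalities. ∎

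**End of the proof.** The quantity to be estimated in Theorem B is
$$R_h(\zeta_s,1)+R_h(\tilde\zeta_s,1)-\mathcal K.$$
Take the sequence $h\to0$ of Section 7 to realize the upper limit of its modulus, and fix a small $s$.

Consider $p$ with $\delta(x)>s$. Then $T(p)\ge2s$. If $T(p)<\infty$, the Fourier frequencies of $m_p$ lie in $T(p)\mathbb Z$, and $\hat\rho_s$ vanishes at the nonzero ones. So (7.1) says that $m_p$ has mean density $1$.

Let $j_p$ be the periodic primitive of $m_p-d\lambda$ with mean zero. Then $\int j_p\rho_s=0$. The function $j_p(\lambda)+\lambda$ is nondecreasing, so averaging over one period on either side of $\lambda$ gives
$$|j_p(\lambda)|\le\pi/T(p).$$
If $T(p)=\infty$, then $m_p=d\lambda$, and we set $j_p=0$.

Put $J_h(\lambda)=(2\pi)^dR_h(\zeta_s,1+2h\lambda)$. These functions are uniformly bounded for $|\lambda|\le h^{-1/2}$. Locally in $\lambda$,
$$dJ_h=\tau\big(\zeta_s^2E(d\lambda)\big)-(1+o(1))\Big(\int\zeta_s^2\,dp\Big)d\lambda.\tag{8.3}$$
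By Helly's theorem, a subsequence converges almost everywhere to a bounded function $J$ with $dJ=\int\zeta_s^2(m_p-d\lambda)\,dp$. Proposition 5.1(3) gives $\int J\rho_s=0$. Hence
$$J=\int\zeta_s^2\,j_p\,dp,\qquad|J|\le\pi\int\frac{dp}{T(p)}\quad\text{almost everywhere}.$$

By (8.3), $J_h(\lambda)+C\lambda$ is nondecreasing near $0$. Comparing $J_h(0)$ with nearby points of convergence, we get $\limsup|J_h(0)|\le\pi\int dp/T$. With Proposition 5.1(2), the upper limit in Theorem B is therefore at most
$$\frac\pi{(2\pi)^d}\int\frac{dp}{T(p)}+\varepsilon(s).$$
Let $s\to0$. The second inequality of the theorem was proved in Section 4. ∎
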